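\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\I{\mathbb{I}}
\def\i{\mathrm i}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\E{\mathrm E}
\def\F{\mathcal F}
\def\cP{\mathcal P}
\def\cH{\mathcal H}
\def\K{\mathcal K}
\def\sm{\mathfrak s}
\def\la{\lambda}
\def\vep{\varepsilon}
\def\Var{\operatorname{Var}}
\def\ent{\operatorname{ent}}
\def\limd{\stackrel{\rm d}{\longrightarrow}}
\def\limfdd{\stackrel{\rm fdd}{\longrightarrow}}
\newcommand{\noi}{\noindent}

\begin{document}

\title{Edge effects for negatively dependent random fields:\\ the area law implies the central limit theorem}
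\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A stationary random field or random measure in dimension $d\ge2$ obeys the area law if the variance of its sum over a large ball is at most of the order of the surface area. We prove that this second order property implies the central limit theorem for every system with completely positive entropy, in particular for all tail trivial systems and all factors of i.i.d.\ fields. No mixing rate, higher moment or linear structure is needed; on $\Z^d$ we assume that the spectral density is bounded. Sums over dilated smooth convex bodies of positive curvature converge jointly to a white noise carried by their boundaries. For an arbitrary ergodic system the same holds after its zero entropy part is subtracted. The result is sharp: a bounded spectral density forces the central limit theorem in this class if and only if it obeys the area law. As an application, charge fluctuations of lattice Coulomb gases are Gaussian at all temperatures. We also find all anisotropic scaling limits of negatively dependent linear fields over semialgebraic domains, which answers a question of Surgailis.

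\medskip

\noi {\it Keywords:} random field, negative dependence, edge effect, hyperuniformity, central limit theorem, completely positive entropy, spectral density, Coulomb gas, scaling transition
\end{abstract}

\section{Introduction}

Let $X=\{X(t);\,t\in\Z^d\}$ be a stationary random field (RF) with spectral density $f$. One speaks of long-range, short-range or negative dependence (ND) according as $f(u)$ tends to infinity, to a positive constant or to zero when $u\to0$. Under ND the terms of the sum
\begin{equation}\label{S}
S(\la A):=\sum_{t\in\la A\cap\Z^d}X(t),\qquad \la\to\infty,
\end{equation}
over a dilated bounded set $A\subset\R^d$ largely cancel. When the cancellation is strong enough, only the terms near the boundary matter. This is the {\it edge effect}. We say that $X$ obeys the {\it area law} if
\begin{equation}\label{area}
\liminf_{\la\to\infty}\la^{1-d}\Var S(\la A)<\infty
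\end{equation}
for the unit ball $A$. The same definition applies to a stationary random measure $\xi$ on $\R^d$, with $\xi(\la A)$ in place of $S(\la A)$. Point processes with variance of surface order are called hyperuniform of class I \cite{tor2018,lr2025}, and by Beck's theorem \cite{beck1987} no point process has variance of smaller order.

For linear RFs, edge effects were found by Lahiri and Robinson \cite{lah2016}. Surgailis \cite{sur2020,sur2023} studied sums of planar linear ND RFs over rectangles with sides of order $\la$ and $\la^\gamma$. He proved that they undergo a scaling transition in the sense of \cite{ps2015}, and that the edge effect produces fractional Brownian sheets with a Hurst parameter equal to zero. In \cite[Remark 3]{sur2023} he asked for the limits over general sets, expecting that under ND they live on the boundary. He also pointed out that spectral computations of the limit covariance remain valid for non-Gaussian RFs. This leaves two questions: what is the limit, and for which RFs is it Gaussian?

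The same questions have a long history in statistical physics, beginning with Martin and Yalcin \cite{mar1980} and Lebowitz \cite{leb1983}. Limit covariances given by integrals over the common boundary of two sets are known when the correlation measure has a finite first moment \cite{sod2023,kri2024,jal2025}; see also \cite{ant2026}. Gaussianity has required much more. The known results use special structure, such as a moving-average representation \cite{lah2016,sur2023,spo2024} or determinantal correlations \cite{sos2002}, or else quantitative weak dependence, such as clustering or summability of cumulants of all orders \cite{mar1980,naz2012,kri2024,jal2025} or a mixing rate \cite{fli2026}.

Our main result is that none of this is needed. Let $d\ge2$ and suppose only that the system has completely positive entropy (CPE). This qualitative property holds for all tail trivial systems, such as extremal Gibbs states, and for all factors of i.i.d.\ RFs or Poisson processes. {\it Then the area law alone implies the central limit theorem} (CLT). More precisely, jointly for smooth convex bodies $A$ of positive curvature,
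\begin{equation}\label{main}
\la^{-(d-1)/2}\big(\xi(\la A)-\E\xi(\la A)\big)\ \limfdd\ W_f(A),
\end{equation}
where $W_f$ is the centered Gaussian family with covariance
\begin{equation}\label{Rf}
R_f(A,B):=\int_{\partial A\cap\partial B}\sigma_f(\nu)\,\d\sm,\qquad
\sigma_f(\nu):=(2\pi)^{d-1}\int_\R f(r\nu)\,\frac{\d r}{r^2}.
\end{equation}
Here $\nu$ is the unit normal and $\sm$ the surface measure. We call $W_f$ the {\it boundary white noise}. Theorem \ref{thmR} proves more: \eqref{main} holds for {\it every ergodic} random measure obeying the area law, if the mean is replaced by the conditional mean given the zero entropy factor. Theorem \ref{thmZ} gives the same for the sums \eqref{S} when $f$ is bounded. It follows that charge fluctuations in lattice Coulomb gases are Gaussian at every temperature (Corollary \ref{corGD} and Example \ref{exC}).

Theorem \ref{thmconv} is a converse. If a bounded $f$ violates the area law, however slightly, then some factor of an i.i.d.\ RF has spectral density $f$ and violates the CLT. For rectangles such an example exists for every $f$ for which the variance diverges. Domains with flat faces therefore call for more structure. For linear RFs satisfying the ND assumption of \cite{sur2023}, Theorem \ref{thmND} finds the limits over semialgebraic domains for all anisotropic scalings, in every dimension and including the logarithmic cases.

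The reason for \eqref{main} is the following. Under the area law, a curved boundary spreads the variance of the sum over all frequencies. For the ball, the normalized sum is close to the solution at time $\la$ of a wave equation with stationary initial data. The wave group is unitary on $L^2(\Omega)$, so martingale approximation in the manner of Gordin \cite{gor1969} works uniformly in $\la$ and requires no rate. The closest precedents known to us are the CLTs for Fourier transforms at almost every fixed frequency, due to Peligrad and Wu \cite{pel2010}, Cohen and Conze \cite{coh2013}, Peligrad and Zhang \cite{pel2019} and, for CPE random measures, Bj\"orklund \cite{bjo2026}. The idea that a qualitative assumption suffices at typical frequencies comes from this line of work. Those theorems concern modulated sums and do not cover the zero frequency, that is, the sums \eqref{S}. Convergence to a Gaussian law for the wave equation was proved under mixing rates in \cite{dud2002}.

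Sec.~2 contains the definitions and a Gaussianity criterion. Sec.~3 deals with random measures, Sec.~4 with lattice RFs and the converse, and Sec.~5 with anisotropic scaling.

\smallskip

{\it Notation.} Throughout, $d\ge2$, and limits are taken as $\la\to\infty$ unless stated otherwise. We write $\limfdd$ for convergence of finite-dimensional distributions, $\|\cdot\|$ for the norm in $L^2(\Omega)$, $|\cdot|$ for the Euclidean norm, $e_1,\dots,e_d$ for the standard basis, $\I$ for indicators and $C,c$ for unimportant positive constants. Functions on $\Pi^d:=[-\pi,\pi)^d$ are extended periodically to $\R^d$; this applies to $f$ in \eqref{Rf} in the lattice case. Fourier transforms are $\widehat\phi(v)=\int\e^{\i v\cdot x}\phi(x)\d x$ and $\widehat c(u)=\sum_s\e^{\i u\cdot s}c(s)$. Spectral densities are even and are normalized by ${\rm Cov}(X(0),X(t))=\int_{\Pi^d}\e^{\i t\cdot u}f(u)\d u$.

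\section{Preliminaries and assumptions}

Let $\Z^d$ or $\R^d$ act measurably on a standard probability space $(\Omega,\F,\mathrm P)$ by measure preserving maps $T^x$, and put $U^xY:=Y\circ T^x$. A stationary RF has the form $X(t)=U^tX(0)$ with real $X(0)\in L^2$. A stationary random measure is a locally finite signed random measure $\xi$ such that $\xi(B+x)=U^x\xi(B)$ and $\E|\xi|(B)^2<\infty$ for bounded Borel sets $B$. We write $\xi(\phi):=\int\phi\,\d\xi$.

\begin{definition}
For a $\Z^d$-action and a finite partition $\alpha$ of $\Omega$, let
$$
\ent(\alpha):=\lim_{n\to\infty}n^{-d}H\Big(\bigvee_{t\in\{1,\dots,n\}^d}T^t\alpha\Big),
$$
where $H$ is Shannon entropy. The {\it Pinsker $\sigma$-field} $\cP$ is the largest $\sigma$-field all of whose finite partitions have $\ent(\alpha)=0$. For an $\R^d$-action, $\cP$ is the Pinsker $\sigma$-field of its restriction to $a\Z^d$, $a>0$. The action, and any RF or random measure defined on it, is called {\it CPE} if $\cP$ is trivial.
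\end{definition}

The $\sigma$-field $\cP$ is invariant under all $T^x$ and contains the invariant events. It does not depend on $a$, because by Abramov's formula the entropy of the restriction to $a\Z^d$ is proportional to $a^d$. See \cite{con1972} for these facts. We put
$$
X^\circ(t):=X(t)-\E[X(t)|\cP],\qquad \xi^\circ(\phi):=\xi(\phi)-\E[\xi(\phi)|\cP].
$$
Under CPE this is the usual centering.

We recall why tail triviality implies CPE. Let $\F$ be generated by a RF or random measure, and suppose that the $\sigma$-fields generated by its restrictions to $\{|x|>n\}$ decrease to the trivial one. Given a nontrivial $\alpha$, choose a finite partition $\alpha'$ which depends on a bounded region and is not independent of $\alpha$. Let $\ent_n$ refer to the action of $n\Z^d$. Tail triviality gives $\ent_n(\alpha')\to H(\alpha')$, and so $n^d\ent(\alpha)\ge\ent_n(\alpha)\ge\ent_n(\alpha')-H(\alpha'|\alpha)>0$ for large $n$.

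Order $\Z^d$ lexicographically, so that $s^-:=s-e_d$ is the predecessor of $s$. We use Kami\'nski's extension of the Rokhlin--Sinai theorem on perfect partitions \cite{kam1981}; see also \cite{kam1994}.

\smallskip

\noi {\it For every ergodic $\Z^d$-action there is a $\sigma$-field $\F_0$ such that, modulo null sets, the $\sigma$-fields $\F_s:=T^{-s}\F_0$ increase with $s$, $\bigvee_s\F_s=\F$, $\bigcap_s\F_s=\cP$, and $\bigvee_{s\in L}\F_s=\bigcap_{s\notin L}\F_s$ for every nonempty proper initial segment $L\subset\Z^d$ without a largest element.}

\smallskip

\noi Applying the martingale convergence theorem to one coordinate of $s$ after another, we obtain
\begin{equation}\label{dec}
\cH:=L^2(\F)\ominus L^2(\cP)=\bigoplus_{s\in\Z^d}U^s\big(L^2(\F_0)\ominus L^2(\F_{0^-})\big).
\end{equation}
These spaces are complex. Fix a real orthonormal basis $\{\vep_j\}$ of $L^2(\F_0)\ominus L^2(\F_{0^-})$ and put $\vep_j(s):=U^s\vep_j$. Every $Y\in\cH$ has an orthonormal expansion $Y=\sum_{j,s}y_j(s)\vep_j(s)$. For a bounded Borel function $m$ on $\Pi^d$, let $m(U)$ be the operator on $\cH$ which multiplies each $\widehat y_j$ by $m$. It equals $U^t$ for $m(u)=\e^{\i t\cdot u}$, and it vanishes if $m=0$ a.e.

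Let $\K$ be the class of convex bodies in $\R^d$ whose boundary is $C^\infty$ and has positive Gaussian curvature. For $A\in\K$ and $v\neq0$ put
$$
h^+_A(v):=\max_{x\in A}x\cdot v,\qquad h^-_A(v):=\min_{x\in A}x\cdot v=-h_A^+(-v).
$$
Then $\nabla h_A^+(v)$ is the point of $\partial A$ with outer normal $v/|v|$. Let $K_A(v)$ be the curvature at that point. The Hessian of $h_A^+$ at $v$ is nonnegative definite, its kernel is $\R v$, and the product of its nonzero eigenvalues is $|v|^{1-d}/K_A(v)$ \cite[\S2.5]{sch2014}. With $\tau:=(d+1)/2$, define
$$
g_{A,\la}:=\la^{-(d-1)/2}\,\widehat{\I_{\la A}},\qquad
w_{A,\la}:=\sum_\pm\kappa^\pm_A\,\e^{\i\la h_A^\pm},\qquad
\kappa_A^\pm(v):=\frac{(2\pi)^{(d-1)/2}\,\e^{\mp\i\pi\tau/2}}{K_A(\pm v)^{1/2}}.
$$
The classical stationary phase formula for $\widehat{\I_A}$ \cite{her1962} states that, uniformly in $v\ne0$ and $\la>0$,
\begin{equation}\label{herz}
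|v|^\tau g_{A,\la}(v)=w_{A,\la}(v)+O\big(1\wedge|\la v|^{-1}\big).
\end{equation}

\begin{lemma}\label{lemosc}
Let $A,B\in\K$.

\smallskip

\noi (i) Let $\alpha,\alpha'\in\{+,-\}$, $\theta\in\R^d$ and $F\in L^1(\R^d)$. If $\theta\ne0$ or $\alpha\ne\alpha'$, then
\begin{equation}\label{osc}
\int_{\R^d}\exp\big\{\i\la\big(h_A^\alpha(v+\theta)-h_B^{\alpha'}(v)\big)\big\}F(v)\,\d v\to0.
\end{equation}

\noi (ii) Let $f\ge0$ be even and measurable on $\R^d$, and put
\begin{equation}\label{J}
J(f):=\int_{\R^d}|v|^{-d-1}f(v)\,\d v.
\end{equation}
If $J(f)<\infty$, then $g_{A,\la}-|v|^{-\tau}w_{A,\la}\to0$ in $L^2(f\d v)$ and $\int g_{A,\la}\overline{g_{B,\la}}f\,\d v\to R_f(A,B)$. In all cases
\begin{equation}\label{varlim}
\int|g_{A,\la}|^2f\,\d v\to R_f(A,A),\qquad cJ(f)\le R_f(A,A)\le CJ(f).
\end{equation}
\end{lemma}

\noi {\bf Proof.} (i) The function $\psi(v):=h_A^\alpha(v+\theta)-h_B^{\alpha'}(v)$ is smooth off $\{0,-\theta\}$. Let $E:=\{\nabla\psi=0\}$. Outside $E$ it can be used as a local coordinate, so it maps $F\,\I_{E^c}\d v$ to an absolutely continuous measure on $\R$. By the Riemann--Lebesgue lemma, the integral over $E^c$ tends to zero.

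At almost every $v\in E$ the Hessian of $\psi$ vanishes, that is, the Hessian of $h_A^\alpha$ at $v+\theta$ equals that of $h_B^{\alpha'}$ at $v$. Comparing kernels gives $\theta\in\R v$. Since $d\ge2$, this confines $v$ to a null set if $\theta\neq0$. If $\alpha\ne\alpha'$, the two Hessians are nonzero and of opposite signs. In both cases $E$ is null, and \eqref{osc} follows.

(ii) Let $J(f)<\infty$. The first claim follows from \eqref{herz} by dominated convergence. It remains to find the limit of $\int w_{A,\la}\overline{w_{B,\la}}|v|^{-d-1}f\,\d v$. By (i), only the two terms with equal signs matter. Take $\theta=0$ and $\alpha=\alpha'=+$ above. On $E$ we have $\psi(v)=v\cdot\nabla\psi(v)=0$ by homogeneity, and $K_A=K_B$ a.e.\ by equality of the Hessians. The other term is reduced to this one by $v\mapsto-v$. The limit is therefore
$$
2(2\pi)^{d-1}\int_{\{\nabla h_A^+=\nabla h_B^+\}}\frac{f(v)\,\d v}{K_A(v)|v|^{d+1}}.
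$$
Pass to polar coordinates and use the Gauss map, under which $\d\sm=\d\nu/K_A(\nu)$. We get the integral of $\sigma_f(\nu)$ over those points of $\partial A\cap\partial B$ at which the two outer normals agree. These are almost all points of $\partial A\cap\partial B$, since transversal intersections form a null set and opposite normals occur at no more than one point. This proves (ii) when $J(f)<\infty$. If $J(f)=\infty$, apply the result to $(f\wedge n)\I(|v|>1/n)$ and let $n\to\infty$. \hfill$\Box$

\begin{definition}
A {\it phase} is a function on $\Pi^d$ of the form $\psi(u)=h_A^\pm(u+2\pi k)$, with $A\in\K$ and $k\in\Z^d$. A {\it wave} is a family of random variables
\begin{equation}\label{wave}
Z_\la=\sum_{l=1}^p\e^{\i\la\psi_l}(U)\,Y_l,\qquad\la>0,
\end{equation}
where the $\psi_l$ are phases and the $Y_l\in\cH$ do not depend on $\la$.
\end{definition}

The following Gaussianity criterion imposes no condition on the $Y_l$.

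\begin{proposition}\label{propG}
Let the $\Z^d$-action be ergodic and let $S_\la$ be real random variables with $\E S_\la^2\to\varsigma^2<\infty$. Suppose that for every $\eta>0$ there is a wave such that $\limsup\|S_\la-Z_\la\|\le\eta$. Then $\E[\e^{\i S_\la}|\cP]\to\e^{-\varsigma^2/2}$ in $L^1$.
\end{proposition}

\noi {\bf Proof.} For real $Z$ put $\Delta(Z):=\E\big|\E[\e^{\i Z}|\cP]-\e^{-\|Z\|^2/2}\big|$. Then $|\Delta(Z)-\Delta(Z')|\le2\|Z-Z'\|$. The complex conjugate of $\e^{\i\la\psi}(U)Y$ is $\e^{\i\la\psi'}(U)\overline Y$, where $\psi'(u)=-\psi(-u)$ agrees a.e.\ with a phase. Hence the real part of a wave is a wave, and it suffices to prove $\Delta(Z_\la)\to0$ for a real wave \eqref{wave}.

Let $y_{lj}(s)$ be the coefficients of $Y_l$. Then
$$
Z_\la=\sum_{j,s}c_j(s)\vep_j(s),\qquad \widehat c_j=\sum_{l=1}^p\e^{\i\la\psi_l}\,\widehat y_{lj},
$$
with real $c_j(s)$ depending on $\la$. As $|\e^{\i\la\psi_l}|=1$, the terms with $j>N$ have small total norm for large $N$, uniformly in $\la$. So we may assume that $j\le N$. Put $\zeta_s:=\sum_jc_j(s)\vep_j(s)$. This variable is $\F_s$-measurable and $\E[\zeta_s|\F_{s^-}]=0$.

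\smallskip

\noi {\it Step 1: dispersion.} Let $b_{ij}(s):=c_i(s)c_j(s)$. These sequences are bounded in $\ell^1(\Z^d)$, uniformly in $\la$. By Parseval's identity,
$$
\widehat b_{ij}(\theta)=(2\pi)^{-d}\sum_{l,l'}\int_{\Pi^d}\e^{\i\la(\psi_l(u+\theta)-\psi_{l'}(u))}\,\widehat y_{li}(u+\theta)\,\overline{\widehat y_{l'j}(u)}\,\d u.
$$
Let $\theta\in\Pi^d\setminus\{0\}$. Split the integral according to the translate of $\Pi^d$ which contains $u+\theta$. Each piece has the form \eqref{osc} with a shift in $\theta+2\pi\Z^d$, which is nonzero. Hence
\begin{equation}\label{bhat}
\widehat b_{ij}(\theta)\to0\quad\text{boundedly, for every }\theta\in\Pi^d\setminus\{0\}.
\end{equation}

\noi {\it Step 2: the Lindeberg condition.} By \eqref{bhat}, $\sum_sc_j(s)^4=(2\pi)^{-d}\int_{\Pi^d}|\widehat b_{jj}|^2\d\theta\to0$. Write $c(s)=(c_j(s))_{j\le N}$ and $\vep=(\vep_j)_{j\le N}$. Then $c_*:=\sup_s|c(s)|\to0$, and for every $\delta>0$
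\begin{equation}\label{lind}
\sum_s\E\big[\zeta_s^2\,\I(|\zeta_s|>\delta)\big]\le\sum_s|c(s)|^2\;\E\big[|\vep|^2\,\I(c_*|\vep|>\delta)\big]\to0.
\end{equation}

\noi {\it Step 3: conditional variances.} If $Y\in L^2$ has mean zero, its spectral measure $\mu_Y$ has no atom at $0$, by ergodicity. Thus \eqref{bhat} gives
$$
\Big\|\sum_sb_{ij}(s)U^sY\Big\|^2=\int_{\Pi^d}|\widehat b_{ij}|^2\d\mu_Y\to0.
$$
By density and the $\ell^1$ bound, $\sum_sb_{ij}(s)U^sY\to0$ in $L^1$ for all $Y\in L^1$ with mean zero. Taking $Y=\E[\vep_i\vep_j|\F_{0^-}]-\I(i=j)$ and summing over $i,j$, we get
\begin{equation}\label{condvar}
\sum_s\E[\zeta_s^2|\F_{s^-}]-\|Z_\la\|^2\to0\quad\text{in }L^1.
\end{equation}

\noi {\it Step 4: conclusion.} Suppose that $\Delta(Z_\la)\not\to0$. Consider the events on which the real or imaginary part of $\E[\e^{\i Z_\la}|\cP]-\e^{-\|Z_\la\|^2/2}$ is larger than $\delta$ or smaller than $-\delta$. We find $\delta>0$, a sequence $\la\to\infty$ along which $\|Z_\la\|$ converges, and events $E_\la\in\cP$ such that
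\begin{equation}\label{contra}
\mathrm P(E_\la)\ge\delta,\qquad\big|\E[\e^{\i Z_\la}|E_\la]-\e^{-\|Z_\la\|^2/2}\big|\ge\delta.
\end{equation}
Keep finitely many sites $s_1<\dots<s_n$, depending on $\la$, so that the other terms of $Z_\la$ have total variance $o(1)$. The $\zeta_{s_r}$ form a martingale difference array, the past of the $r$th term being $\F_{s_r^-}$. Since $E_\la\in\F_s$ for all $s$, this remains true under $\mathrm P(\cdot|E_\la)$, with the same conditional variances. Relations \eqref{lind} and \eqref{condvar} persist because $\mathrm P(E_\la)\ge\delta$. By the martingale CLT \cite[\S3.2]{hal1980}, an array which satisfies the Lindeberg condition, and whose summed conditional variances tend in probability to a constant, has asymptotically normal sums with that variance. This contradicts \eqref{contra}. \hfill$\Box$

\section{Edge effects for random measures}

We say that convergence of finite-dimensional distributions holds {\it conditionally on $\cP$} if the conditional characteristic functions converge in $L^1$ to the (nonrandom) characteristic functions of the limit. This implies ordinary convergence.

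\begin{theorem}\label{thmR}
Let $\xi$ be a stationary random measure on $\R^d$, $d\ge2$, with locally finite second moments, and let the action be ergodic. Then:
\begin{itemize}
\item $\xi^\circ$ has a spectral density $f$, and $\la^{1-d}\,\E\xi^\circ(\la A)^2\to R_f(A,A)\in[0,\infty]$ for all $A\in\K$. The limit is zero only if $\xi$ is $\cP$-measurable.
\item If $J(f)<\infty$, and in particular if $\xi$ obeys the area law, then conditionally on $\cP$
$$
\la^{-(d-1)/2}\,\xi^\circ(\la A)\ \limfdd\ W_f(A),\qquad A\in\K.
$$
\item If $\xi$ is CPE, is not deterministic and obeys the area law, then for every $A\in\K$
$$
\la^{1-d}\Var\xi(\la A)\to R_f(A,A)\in(0,\infty)\qquad\text{and}\qquad
\frac{\xi(\la A)-\E\xi(\la A)}{\sqrt{\Var\xi(\la A)}}\ \limd\ N(0,1).
$$
\end{itemize}
\end{theorem}

\noi {\bf Proof.} {\it Step 1: choice of a lattice.} The $a\Z^d$-invariant functions in $L^2$ carry a representation of the compact group $\R^d/a\Z^d$. They are thus spanned by eigenfunctions with eigenvalues in $(2\pi/a)\Z^d$. There are only countably many eigenvalues, so $a\Z^d$ acts ergodically for all but countably many $a$. After a change of the unit of length we may assume that $\Z^d$ acts ergodically.

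\smallskip

\noi {\it Step 2: spectral representation.} By the Bochner--Schwartz theorem there is an even tempered measure $\mu$ with $\|\xi^\circ(\phi)\|^2=\int|\widehat\phi|^2\d\mu$ for $\phi\in C_c^\infty$. The map $\widehat\phi\mapsto\xi^\circ(\phi)$ extends to an isometry $\Psi:L^2(\mu)\to\cH$.

Let $\phi$ be a bounded Borel function with bounded support, and let $\chi_\epsilon$ be a smooth compactly supported approximate identity. By strong continuity of $U^x$,
$$
\xi^\circ(\phi*\chi_\epsilon)=\int\chi_\epsilon(x)\,U^x\xi^\circ(\phi)\,\d x\to\xi^\circ(\phi)\quad\text{in }L^2,\qquad\epsilon\to0.
$$
So $\widehat\phi\,\widehat\chi_\epsilon$ converges in $L^2(\mu)$, necessarily to its pointwise limit $\widehat\phi$. Hence $\xi^\circ(\phi)=\Psi(\widehat\phi)$ for such $\phi$ too.

Stationarity gives
\begin{equation}\label{inter}
\Psi(mg)=m(U)\Psi(g),\qquad g\in L^2(\mu),
\end{equation}
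for $m(v)=\e^{\i t\cdot v}$, $t\in\Z^d$. By a monotone class argument \eqref{inter} holds for all bounded periodic Borel functions $m$. For a bounded Lebesgue null Borel set $N$, the choice $g=\I_N$, $m=\I_{N+2\pi\Z^d}$ yields $\mu(N)=0$. Thus $\mu=f\d v$. Since $\la^{-(d-1)/2}\xi^\circ(\la A)=\Psi(g_{A,\la})$, the first statement follows from \eqref{varlim}.

\smallskip

\noi {\it Step 3: approximation by waves.} We have $\E\xi^\circ(\la A)^2\le\Var\xi(\la A)$, so the area law implies $J(f)<\infty$ by \eqref{varlim}. Assume $J(f)<\infty$, which means that $|v|^{-\tau}\in L^2(\mu)$. Let $Q_k:=\Pi^d+2\pi k$ and $Q^N:=\bigcup_{|k|\le N}Q_k$. By Lemma \ref{lemosc}(ii),
$$
\limsup_{\la\to\infty}\big\|\Psi(g_{A,\la})-\Psi\big(\I_{Q^N}|v|^{-\tau}w_{A,\la}\big)\big\|^2\le C\int_{\R^d\setminus Q^N}|v|^{-d-1}f(v)\,\d v,
$$
which is small for large $N$. By \eqref{inter},
\begin{equation}\label{iswave}
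\Psi\big(\I_{Q^N}|v|^{-\tau}w_{A,\la}\big)=\sum_{|k|\le N}\sum_\pm\e^{\i\la\psi_k^\pm}(U)\,\Psi\big(\I_{Q_k}|v|^{-\tau}\kappa_A^\pm\big),
\qquad\psi^\pm_k(u):=h_A^\pm(u+2\pi k),
\end{equation}
and this is a wave. Waves form a linear space, and the covariances of the $\Psi(g_{A,\la})$ converge to $R_f$ by Lemma \ref{lemosc}(ii). Proposition \ref{propG} therefore applies to every real linear combination of these variables. This proves the second statement. The third follows from the first two. \hfill$\Box$

\begin{remark}
The centering cannot be replaced by the mean for general ergodic systems. If $\xi(\d x)=\cos(\theta\cdot x+\zeta)\d x$, with $\theta\ne0$ and $\zeta$ uniform on $[0,2\pi)$, then $\la^{-(d-1)/2}\xi(\la A)$ is uniformly bounded and does not tend to zero. The theorem also fails for $d=1$, where the boundary has only two points. For instance, the sums of $X(t)=\vep(t)-\vep(t-1)$ with bounded i.i.d.\ $\vep(t)$ are bounded.
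\end{remark}

\section{Edge effects for lattice random fields}

By \eqref{dec}, for an ergodic $\Z^d$-action the RF $X^\circ$ always has a spectral density $f$. Let $S^\circ$ denote the sums \eqref{S} of $X^\circ$.

\smallskip

\noi {\bf Assumption (F)$_{\rm B}$} \ The spectral density $f$ of $X^\circ$ is bounded.

\smallskip

This holds whenever $X$ itself has a bounded spectral density, because the RFs $X^\circ$ and $X-X^\circ$ are orthogonal. Under (F)$_{\rm B}$, the condition $J(f)<\infty$ for the periodic extension of $f$ is equivalent to $\int_{\Pi^d}|u|^{-d-1}f(u)\d u<\infty$.

\begin{theorem}\label{thmZ}
Let $X$ be a stationary RF on $\Z^d$, $d\ge2$, satisfying Assumption (F)$_{\rm B}$, and let the action be ergodic. Then all statements of Theorem \ref{thmR} hold with $S(\la A)$ and $S^\circ(\la A)$ in place of $\xi(\la A)$ and $\xi^\circ(\la A)$.
\end{theorem}

\noi {\bf Proof.} Let $\Psi:L^2(\Pi^d,f\d u)\to\cH$ be the isometry which maps $\e^{\i t\cdot u}$ to $X^\circ(t)$. It satisfies \eqref{inter}, and
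$$
\la^{-(d-1)/2}S^\circ(\la A)=\Psi(G_{A,\la}),\qquad G_{A,\la}(u):=\la^{-(d-1)/2}\sum_{t\in\Z^d}\I_{\la A}(t)\,\e^{\i t\cdot u}.
$$
Let $\chi$ be a smooth even probability density supported in the unit ball and positive inside it, and let $\chi_\epsilon:=\epsilon^{-d}\chi(\cdot/\epsilon)$, $0<\epsilon<1$. Define $G^\epsilon_{A,\la}$ like $G_{A,\la}$, with $\I_{\la A}*\chi_\epsilon$ in place of $\I_{\la A}$. By Poisson summation,
\begin{equation}\label{poi}
G^\epsilon_{A,\la}(u)=\sum_{k\in\Z^d}\widehat\chi(\epsilon u^k)\,g_{A,\la}(u^k),\qquad u^k:=u+2\pi k.
\end{equation}

\noi {\it Step 1: the smoothing error.} Let $n_\la$ be the number of lattice points within distance $\epsilon$ of $\la\partial A$, and let $\sm_\la$ be the surface measure on $\la\partial A$. At each such point $(\sm_\la*\chi_{4\epsilon})(t)\ge c/\epsilon$. By Poisson summation again,
$$
n_\la\le C\epsilon\sum_t(\sm_\la*\chi_{4\epsilon})(t)=C\epsilon\la^{d-1}\sum_k\widehat\sm_1(2\pi\la k)\,\widehat\chi(8\pi\epsilon k).
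$$
Because the curvature does not vanish, $\widehat\sm_1$ tends to zero at infinity, and the last sum tends to $\sm(\partial A)$. The functions $\I_{\la A}$ and $\I_{\la A}*\chi_\epsilon$ agree at all other lattice points, so Parseval's identity gives
\begin{equation}\label{smooth}
\limsup_{\la\to\infty}\int_{\Pi^d}|G_{A,\la}-G^\epsilon_{A,\la}|^2f\,\d u\le C\epsilon.
\end{equation}

\noi {\it Step 2: the case $J(f)<\infty$.} Put
$$
G^{\epsilon,N}_{A,\la}(u):=\sum_{|k|\le N}\widehat\chi(\epsilon u^k)\,|u^k|^{-\tau}w_{A,\la}(u^k).
$$
For fixed $\epsilon$, the tail of the series \eqref{poi} is small uniformly in $u$ and $\la$, by \eqref{herz} and the rapid decay of $\widehat\chi$. Combine this with Lemma \ref{lemosc}(ii) and \eqref{smooth}. We see that $\limsup_\la\|\Psi(G_{A,\la})-\Psi(G^{\epsilon,N}_{A,\la})\|$ is as small as we wish if $\epsilon$ is small and then $N$ is large. As in \eqref{iswave}, $\Psi(G^{\epsilon,N}_{A,\la})$ is a wave.

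Expand $\int_{\Pi^d}G^{\epsilon,N}_{A,\la}\overline{G^{\epsilon,N}_{B,\la}}f\,\d u$ as a double sum over $k,k'$. The terms with $k\ne k'$ tend to zero by \eqref{osc} with $\theta=2\pi(k-k')$. By Lemma \ref{lemosc}(ii), the sum of the others tends to $R_{\tilde f}(A,B)$, where $\tilde f(v)=\widehat\chi(\epsilon v)^2\,\I_{Q^N}(v)f(v)$. Letting $N\to\infty$ and then $\epsilon\to0$, we conclude that
\begin{equation}\label{covZ}
\int_{\Pi^d}G_{A,\la}\overline{G_{B,\la}}f\,\d u\to R_f(A,B).
\end{equation}
Proposition \ref{propG} now gives the conditional convergence to $W_f$.

\smallskip

\noi {\it Step 3: the case $J(f)=\infty$.} The proof of \eqref{covZ} is valid for any bounded even $f\ge0$ on $\Pi^d$ with $J(f)<\infty$. Apply it to $f(u)\I(|u|>\delta)$ and let $\delta\to0$. This gives $\la^{1-d}\E S^\circ(\la A)^2\to\infty$, so the area law fails in this case. \hfill$\Box$

\medskip

Next we show that neither the area law nor the curvature can be dispensed with. Let $f\ge0$ be bounded, even and not a.e.\ zero on $\Pi^d$. We say that $f$ {\it forces the CLT} along a family of finite subsets of $\Z^d$ if, for every CPE RF with spectral density $f$, the standardized sums over these sets converge in distribution to $N(0,1)$.

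\begin{theorem}\label{thmconv}
Let $f$ be as above and $A\in\K$. Then:
\begin{itemize}
\item The following are equivalent: (a) $f$ forces the CLT along $\la A\cap\Z^d$; (b) RFs with spectral density $f$ obey the area law; (c) $J(f)<\infty$.
\item There is no sequence of rectangles, with sides parallel to the axes, along which the variance tends to infinity and $f$ forces the CLT.
\end{itemize}
In both statements the counterexamples are factors of i.i.d.\ RFs.
\end{theorem}

\noi {\bf Proof.} Theorem \ref{thmZ} and its proof show that (b) and (c) are equivalent and imply (a). For finite sets $B_n$ put $D_n(u):=\sum_{t\in B_n}\e^{\i t\cdot u}$ and $\varsigma_n^2:=\int_{\Pi^d}|D_n|^2f\,\d u$. Suppose that $\varrho(u)$ is the distance from $u$ to some closed symmetric null set, and that
\begin{equation}\label{conc}
\int_{\{\varrho>\delta\}}|D_n|^2f\,\d u=o(\varsigma_n^2)\qquad(n\to\infty,\ \forall\,\delta>0).
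\end{equation}
If (c) fails, then \eqref{conc} holds for $B_n=nA\cap\Z^d$ and $\varrho(u)=|u|$, by Step 3 above. For rectangles with $\varsigma_n\to\infty$ it holds with $\varrho(u)=\min_i|u_i|$, since $|D_n(u)|\le\prod_i(\pi/|u_i|)$. It is thus enough to construct a counterexample under \eqref{conc}.

Starting from $\delta_1=\infty$, choose alternately $n_k\uparrow\infty$ and $\delta_{k+1}\downarrow0$ so that each of the sets $\{\varrho>\delta_k\}$ and $\{\varrho\le\delta_{k+1}\}$ carries at most a fraction $1/k$ of the integral $\varsigma_{n_k}^2$. Take real $a_k\in\ell^2(\Z^d)$ with
$$
(2\pi)^{-d}|\widehat a_k|^2=f\,\I(\delta_{k+1}<\varrho\le\delta_k),
$$
and put $c_k(s):=\varsigma_{n_k}^{-1}\sum_{t\in B_{n_k}}a_k(t-s)$. Then $1-2/k\le\sum_sc_k(s)^2\le1$.

Let $\eta_k(s),\eta_k'(s)$, $k\ge1$, $s\in\Z^d$, be independent $N(0,1)$ variables, and put
$$
V_k(s):=\sqrt2\;\I\Big(\sum_{|t-s|\le L_k}\eta_k'(t)>0\Big).
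$$
For each $s$ we have $\|V_k(s)-V_k(0)\|\to0$ as $L_k\to\infty$. Fix $L_k$ so large that $\sum_sc_k(s)^2\|V_k(s)-V_k(0)\|^2\le1/k$, and define
$$
X(t):=\sum_k\sum_sa_k(t-s)V_k(s)\eta_k(s).
$$
The variables $V_k(s)\eta_k(s)$ are orthonormal. Hence $X$ is a factor of an i.i.d.\ RF and has spectral density $f$. By construction, as $k\to\infty$,
$$
\Big\|\varsigma_{n_k}^{-1}\sum_{t\in B_{n_k}}X(t)-V_k(0)\sum_sc_k(s)\eta_k(s)\Big\|\to0.
$$
Along $n_k$ the standardized sums therefore converge to the equal mixture of $N(0,2)$ and the point mass at zero. \hfill$\Box$

\medskip

In models of statistical mechanics, a single inequality can supply all the hypotheses of Theorem \ref{thmZ}. For finitely supported $\phi:\Z^d\to\R$ write $X(\phi):=\sum_t\phi(t)X(t)$ and $\mathcal E(\phi):=\sum_t\sum_i(\phi(t+e_i)-\phi(t))^2$.

\begin{corollary}\label{corGD}
Let $X$ be a stationary RF on $\Z^d$, $d\ge2$, such that for some $b<\infty$ and all finitely supported $\phi$
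\begin{equation}\label{GD}
\E\,\e^{X(\phi)}\le\e^{b\,\mathcal E(\phi)}.
\end{equation}
Then, under almost every ergodic component of its law, $X$ has a spectral density $f(u)\le C|u|^2$ and $\la^{-(d-1)/2}S(\la A)\limfdd W_f(A)$, $A\in\K$. The limit is nondegenerate unless $X\equiv0$ under that component.
\end{corollary}

\noi {\bf Proof.} We first pass \eqref{GD} to the components. Let $Y_L$ be the average of $U^s\e^{X(\phi)}$ over a cube of side $L$, and expand $\E Y_L^n$ as an average over $s_1,\dots,s_n$. Every term is at most $\e^{n^2b\mathcal E(\phi)}$. As $L\to\infty$, in all but a vanishing fraction of the terms the translates of $\phi$ are far apart, and such terms are at most $\e^{nb\mathcal E(\phi)}$. Let $\mathcal I$ be the invariant $\sigma$-field. The ergodic theorem and Fatou's lemma show that the $L^n$ norm of $\E[\e^{X(\phi)}|\mathcal I]$ is at most $\e^{b\mathcal E(\phi)}$ for every $n$, hence so is its essential supremum. Thus almost every component satisfies \eqref{GD} for all rational $\phi$, and then for all $\phi$ by Fatou's lemma.

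We may now assume that $X$ is ergodic. Expanding \eqref{GD} at $\phi=0$ gives $\E X(\phi)=0$ and $\E X(\phi)^2\le2b\,\mathcal E(\phi)$. So $X$ has a spectral density $f(u)\le C|u|^2$, and $J(f)<\infty$.

It remains to show that $X^\circ=X$. Let $Y(t):=\E[X(t)|\cP]$. For a cube $B$ with $|B|$ sites, let $\eta:=\I_B\operatorname{sign}Y$, and let $p$ be the law of this finitely valued vector. For $\theta>0$, Jensen's inequality and \eqref{GD} give
$$
\theta|B|\,\E|Y(0)|-H(\eta)=\E\log\big(p(\eta)\e^{\theta X(\eta)}\big)\le\log\sum_zp(z)\,\E\e^{\theta X(z)}\le4db\,\theta^2|B|.
$$
Since $\operatorname{sign}Y(0)$ is $\cP$-measurable, $H(\eta)=o(|B|)$. Letting $|B|\to\infty$ and then $\theta\to0$ yields $Y(0)=0$. Theorem \ref{thmZ} completes the proof. \hfill$\Box$

\begin{example}\label{exC}
The lattice Coulomb gas on $(\Z/L\Z)^d$, with inverse temperature $\beta>0$ and activity $z>0$, gives to an integer configuration $q$ with $\sum_tq(t)=0$ the weight
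$$
\e^{-\frac\beta2\langle q,(-\Delta)^{-1}q\rangle}\prod_t\frac1{2\pi}\int_0^{2\pi}\e^{2z\cos\theta-\i q(t)\theta}\d\theta,
$$
where $\Delta$ is the lattice Laplacian. The limit $z\to\infty$ is the Villain gas. These laws satisfy \eqref{GD} with $b=1/(2\beta)$. This is a classical consequence of the sine-Gordon transformation, cf.\ \cite{fro1978}, and we recall the argument. For $y$ with zero sum, let $Z(y)$ be the partition function with $q-y$ in place of $q$ in the quadratic form. Completing the square gives $\E\e^{q(\phi)}=\e^{\mathcal E(\phi)/(2\beta)}Z(y)/Z(0)$ with $y=-\Delta\phi/\beta$. Let $\varphi$ be the zero sum Gaussian field with covariance $\beta(-\Delta)^{-1}$, plus an independent constant uniform on $[0,2\pi)$. Then $Z(y)=\E\big[\e^{-\i\langle\varphi,y\rangle}\prod_t\e^{2z\cos\varphi(t)}\big]\le Z(0)$.

The bound \eqref{GD} gives tightness and passes to weak limits as $L\to\infty$. So in almost every ergodic component of every such limit, the charges in the sets $\la A$, $A\in\K$, satisfy the conclusion of Corollary \ref{corGD}. This holds for all $d\ge2$, $\beta$ and $z$, including the Kosterlitz--Thouless phase in $d=2$.
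\end{example}

\section{Scaling transition for general domains}

In this section $X(t)=\sum_sa(t-s)\vep(s)$ is a linear RF on $\Z^d$, with real $a\in\ell^2$ and i.i.d.\ innovations of mean zero and variance one. Its spectral density is $f=(2\pi)^{-d}|\widehat a|^2$. For $d=2$ the next assumption is that of \cite{sur2023}.

\smallskip

\noi {\bf Assumption (F)$_{\rm ND}$} \ The density $f$ is continuous on $[-\pi,\pi]^d$, and $f(u)\sim f_0(u)$ as $u\to0$. Here $f_0$ is even, continuous on $\R^d$ and positive off the origin, and for some $\upsilon_1,\dots,\upsilon_d>0$
$$
f_0(c^{1/\upsilon_1}u_1,\dots,c^{1/\upsilon_d}u_d)=cf_0(u)\qquad(c>0).
$$

Thus $f_0$ is comparable to $\rho(u):=\sum_i|u_i|^{\upsilon_i}$, and the area law holds exactly when all $\upsilon_i>1$.

A {\it step function} is a finite real linear combination $\phi$ of indicators of bounded semialgebraic sets. Up to an $\sm$-null set, its discontinuities form a finite union of smooth hypersurfaces. We denote their normal by $\nu$ and the jump of $\phi$ across them by $[\phi]$. Integrals with respect to $\sm$ below extend over these hypersurfaces. We call $\phi$ {\it admissible} if at $\sm$-almost every discontinuity its value equals one of its two one-sided limits. This excludes sets of dimension $d-1$, which can carry as much variance as a boundary. For example, linear combinations of indicators of half-open rectangles and of ellipsoids are admissible, and so is the indicator of any convex polytope with nonempty interior.

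For $\gamma=(\gamma_1,\dots,\gamma_d)\in(0,\infty)^d$ put $\Lambda:={\rm diag}(\la^{\gamma_1},\dots,\la^{\gamma_d})$ and
\begin{equation}\label{Sphi}
S_{\la,\gamma}(\phi):=\sum_{t\in\Z^d}\phi(\Lambda^{-1}t)X(t),\qquad\Gamma:=\sum_i\gamma_i,\qquad m:=\min_i\gamma_i(\upsilon_i\wedge1).
\end{equation}
Let $I$ be the set of indices at which the minimum is attained. Split it into $I_<$, $I_=$ and $I_>$ according as $\upsilon_i<1$, $\upsilon_i=1$ or $\upsilon_i>1$. Let $P_<$, $P_=$ and $P_>$ be the corresponding coordinate projections, equal to zero if the index set is empty.

\begin{theorem}\label{thmND}
Let $X$ be a linear RF on $\Z^d$, $d\ge2$, satisfying Assumption (F)$_{\rm ND}$, and let $\Phi$ be a linear space of admissible step functions. For every $\gamma$,
$$
d_{\la,\gamma}^{-1}S_{\la,\gamma}(\phi)\ \limfdd\ V_\gamma(\phi),\qquad\phi\in\Phi,
$$
where $V_\gamma$ is a centered Gaussian family, linear in $\phi$. Moreover:
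\begin{itemize}
\item If $I_=$ is empty, then $d^2_{\la,\gamma}=\la^{\Gamma-m}$ and
\begin{equation}\label{Q1}
\E V_\gamma(\phi)^2=\int_{\R^d}|\widehat\phi(v)|^2f_0(P_<v)\,\d v+\int[\phi]^2\,\sigma_f(P_>\nu)\,\d\sm.
\end{equation}
\item If $I_=$ is not empty, then $d^2_{\la,\gamma}=\la^{\Gamma-m}\log\la^m$ and
\begin{equation}\label{Q2}
\E V_\gamma(\phi)^2=2(2\pi)^{d-1}\int[\phi]^2f_0(P_=\nu)\,\d\sm.
\end{equation}
\item The limit depends on $\gamma$ only through $I$. For $d=2$ it changes only at $\gamma_2/\gamma_1=(\upsilon_1\wedge1)/(\upsilon_2\wedge1)$, whatever the shape of the domains.
\end{itemize}
\end{theorem}

So the limit is the sum of a bulk RF and an independent noise on the discontinuity set of $\phi$, and one of the two may be absent. For $d=2$, $I=\{1\}$ and $\upsilon_1\ge1$, its variance is a multiple of $\int[\phi]^2|\nu_1|\d\sm$. The fractional Brownian sheet $B_{0,1/2}$ of \cite{sur2020,sur2023} is the restriction of this noise to rectangles.

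The proof uses a lattice point count. For $t\in\Z^d$ put
$$
N_\la(t):=\sum_s\big(\phi(\Lambda^{-1}(s+t))-\phi(\Lambda^{-1}s)\big)^2,\qquad b(t):=\int[\phi]^2\,|t\cdot\nu|\,\d\sm.
$$

\begin{lemma}\label{lemcount}
Let $\phi$ be admissible, and let $t\in\Z^d$ be a primitive vector with $\Lambda t=\la^gt$. Then $N_\la(kt)\le C\la^\Gamma(1\wedge k\la^{-g})$ for all $k\ge1$ and $\la\ge1$. Moreover,
$$
N_\la(kt)=k\la^{\Gamma-g}\big(b(t)+o(1)\big)\quad\text{uniformly in }1\le k\le\la^g/\log\la.
$$
\end{lemma}

\noi {\bf Proof.} Take a cylindrical decomposition of $\R^d$ adapted to $\phi$, with the last coordinate along $t$ \cite[\S2.3]{boc1998}. It shows that $\phi$ has a bounded number of discontinuities on each line $y+\R t$, $y\in t^\perp$. Outside a closed null set, $t^\perp$ splits into finitely many open semialgebraic cells. Over each cell there are finitely many disjoint continuous graphs, and $\phi$ is constant on each graph and on each band between them. By admissibility, the value on a graph equals that on an adjacent band. The sum $\omega(y)$ of the squared jumps of $\phi$ along $y+\R t$ is constant on each cell, and $|t|\int_{t^\perp}\omega(y)\d y=b(t)$ by the area formula.

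The lines in direction $t$ which meet $\Lambda^{-1}\Z^d$ do so in progressions with step $\la^{-g}t$. They are indexed by a lattice in $t^\perp$ of covolume $\la^{g-\Gamma}/|t|$, whose covering radius tends to zero. Each line contributes at most $C(k\wedge\la^g)$ to $N_\la(kt)$, which gives the upper bound. A line over an open cell contributes exactly $k\omega(y)$ if $k\la^{-g}|t|$ is smaller than the gaps between the graphs. For $k\le\la^g/\log\la$ and large $\la$ this holds uniformly on compact subsets of the cells. Convergence of Riemann sums finishes the proof. \hfill$\Box$

\medskip

\noi {\bf Proof of Theorem \ref{thmND}.} By linearity it suffices to treat a single $\phi$. Let $D_\la(u):=\sum_t\phi(\Lambda^{-1}t)\e^{\i t\cdot u}$. The coefficient of $\vep(s)$ in $S_{\la,\gamma}(\phi)$ is
$$
c_\la(s)=(2\pi)^{-d}\int_{\Pi^d}D_\la(u)\,\e^{-\i s\cdot u}\,\overline{\widehat a(u)}\,\d u.
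$$
The set $O:=\{u\in(-\pi,\pi)^d:f(u)>0\}$ is open, and $\widehat a\in L^2(O,\d u/f)$. Given $\eta>0$, choose $p\in C_c^\infty(O)$ with $\int_O|\widehat a-p|^2f^{-1}\d u\le\eta^2$. The Fourier coefficients of $p$ are summable, so by the Cauchy--Schwarz inequality
$$
\sup_s|c_\la(s)|\le C_\eta\sup|\phi|+C\eta\|S_{\la,\gamma}(\phi)\|.
$$
As $d_{\la,\gamma}\to\infty$, convergence of the normalized variances implies $\sup_s|c_\la(s)|=o(d_{\la,\gamma})$, and hence Lindeberg's condition. It remains to prove that convergence.

Consider the symmetric measures $M_\la(\d u):=\la^{m-\Gamma}|D_\la(u)|^2\d u$ on $\Pi^d$, and write $M_\la(g):=\int g\,\d M_\la$. We need the asymptotics of $M_\la(f)$. For $q_t(u):=|1-\e^{\i t\cdot u}|^2$, Parseval's identity gives
\begin{equation}\label{MN}
M_\la(q_t)=(2\pi)^d\la^{m-\Gamma}N_\la(t).
\end{equation}
The average of $q_{ke_i}(u)$ over $1\le k\le\lceil2\pi/\delta\rceil$ is at least $1$ if $\delta<|u_i|\le\pi$. Hence, by Lemma \ref{lemcount},
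\begin{equation}\label{tail}
M_\la\{|u_i|>\delta\}\le C\la^m\big(1\wedge\delta^{-1}\la^{-\gamma_i}\big).
\end{equation}
Integrating against $\upsilon\delta^{\upsilon-1}\d\delta$, we get for every $\upsilon>0$
\begin{equation}\label{mom}
M_\la(|u_i|^\upsilon)\le C\la^{m-\gamma_i(\upsilon\wedge1)}(\log\la)^{\I(\upsilon=1)}.
\end{equation}

\smallskip

\noi \underline{\it Case of empty $I_=$.} Write $f=\sum_if_i$, where $f_i:=f|u_i|^{\upsilon_i}/\rho\le C|u_i|^{\upsilon_i}$. By \eqref{mom}, $M_\la(f_i)\to0$ for $i\notin I$.

\smallskip

\noi {\it Subcase $i\in I_<$.} The substitution $u=\Lambda^{-1}v$ gives
$$
M_\la(f_i)=\int_{\Lambda\Pi^d}\big|\la^{-\Gamma}D_\la(\Lambda^{-1}v)\big|^2\,|v_i|^{\upsilon_i}\,(f/\rho)(\Lambda^{-1}v)\,\d v.
$$
The Riemann sums $\la^{-\Gamma}D_\la(\Lambda^{-1}v)$ converge boundedly to $\widehat\phi(v)$. We have $\gamma_j\upsilon_j\ge m$, with equality exactly for $j\in I_<$. By homogeneity, $(f/\rho)(\Lambda^{-1}v)$ therefore converges boundedly to $(f_0/\rho)(P_<v)$ for a.e.\ $v$. By \eqref{tail}, each of the regions $\{|v_i|>R\}$ and $\{|v_i|\le R<|v_j|\}$ contributes at most $CR^{\upsilon_i-1}$, uniformly in $\la$. We may thus pass to the limit under the integral. Summing over $i\in I_<$ gives the first term of \eqref{Q1}.

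\smallskip

\noi {\it Subcase $i\in I_>$.} We have $\gamma_j\ge m$, with equality exactly for $j\in I_>$. The function $N_\la(t)^{1/2}$ is even and subadditive in $t$, and $N_\la(e_j)=o(\la^{\Gamma-m})$ for $j\notin I_>$. So \eqref{MN} and Lemma \ref{lemcount} give $M_\la(q_t)\to(2\pi)^db(P_>t)$ for all $t\in\Z^d$. Define a symmetric measure $M$ on the torus by
$$
M(g):=(2\pi)^{d-1}\int[\phi]^2\int_\R g(rP_>\nu)\,\frac{\d r}{r^2}\,\d\sm.
$$
Since $\int_\R|1-\e^{\i rx}|^2r^{-2}\d r=2\pi|x|$, we have shown that $M_\la(q_t)\to M(q_t)$. Each function $q_{e_i}(u)\cos(t\cdot u)$ is a linear combination of the $q_s$. Hence the finite measures $q_{e_i}M_\la$ converge weakly to $q_{e_i}M$.

The function $\I(|u_i|>\delta)f_i/q_{e_i}$ is bounded, and the discontinuities of its periodic extension meet each line through the origin in a countable set. It follows that $M_\la(f_i\I(|u_i|>\delta))\to M(f_i\I(|u_i|>\delta))$. By \eqref{tail}, the rest of $M_\la(f_i)$ is at most $C\delta^{\upsilon_i-1}$. Letting $\delta\to0$, we get $M_\la(f_i)\to M(f_i)<\infty$. Finally, $\sum_{i\in I_>}f_i=f$ on the support of $M$, which gives the second term of \eqref{Q1}.

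\smallskip

\noi \underline{\it Case of nonempty $I_=$.} Put $P:=P_=$. By (F)$_{\rm ND}$ and the uniform continuity of $f_0$ on $\{\rho\le1\}$, for every $\eta>0$
$$
|f(u)-f_0(Pu)|\le\eta|Pu|+C_\eta\Big(|u|^2+\sum_{i\notin I_=}|u_i|^{\upsilon_i}\Big),\qquad u\in\Pi^d.
$$
By \eqref{mom}, $M_\la(|Pu|)=O(\log\la)$, while the integral of the last bracket is $O(1)$. So we may replace $f(u)$ by $f_0(Pu)$. We claim that
\begin{equation}\label{loglim}
\frac{M_\la(F\circ P)}{\log\la^m}\to2(2\pi)^{d-1}\int[\phi]^2F(P\nu)\,\d\sm
\end{equation}
for every even continuous $F$ on $P\R^d$ which is homogeneous of degree one. The choice $F=f_0$ then gives \eqref{Q2}.

Both sides of \eqref{loglim} are linear in $F$ and bounded by $C\sup_{|u|=1}|F(u)|$. An even signed measure on the sphere is determined by its cosine transform \cite[\S3.5]{sch2014}. Hence the functions $|t\cdot u|$, with $t\in P\Z^d$ primitive, span a dense subspace, and it suffices to treat them. On $\Pi^d$, the function $|t\cdot u|$ differs by $O(|u|^2)$ from
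$$
2\Big|\sin\frac{t\cdot u}2\Big|=\frac4\pi\sum_{k=1}^\infty\frac{q_{kt}(u)}{4k^2-1}.
$$
Integrate this series using \eqref{MN} and Lemma \ref{lemcount} with $g=m$. The terms with $k\le\la^m/\log\la$ give $\pi^{-1}(2\pi)^d(b(t)+o(1))\log\la^m$, and the others give $O(\log\log\la)$. This proves \eqref{loglim} and the theorem. \hfill$\Box$

\medskip

We close with two remarks on the scope of these results.

\begin{remark}
{\it Sums and integrals.} The question in \cite[Remark 3]{sur2023} is phrased for the integrals $\int\phi(\Lambda^{-1}t)X(\lceil t\rceil)\d t$. Under the edge effect these differ from the sums \eqref{Sphi} at the leading order, and their variance can oscillate. Let $d=2$, $\gamma=(1,1)$, $f=(2\pi)^{-2}(q_{e_1}+q_{e_2})$ and $\phi=\I_{(0,1]^2}$. The variance of the integral is then asymptotic to $2\la(1+\theta^2+(1-\theta)^2)$, where $\theta$ is the fractional part of $\la$. This is why we use \eqref{Sphi}, which for rectangles gives exactly the partial sums of \cite{sur2023}. The long-range dependent part of that question is not treated here.
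\end{remark}

\begin{remark}
{\it Zero entropy.} Theorems \ref{thmR} and \ref{thmZ} say nothing about the conditional mean given $\cP$. For a randomly shifted lattice its study is the classical lattice point problem. We do not know whether a mixing system of zero entropy can have an absolutely continuous spectrum, obey the area law and violate the CLT in balls.
\end{remark}

\end{document}
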